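\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The remainder in Weyl's law]{On the remainder in Weyl's law for negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed negatively curved manifold of any dimension. We prove that its eigenvalue counting function differs from every polynomial by $\Omega(\sqrt{\log\lambda\,\log\log\log\lambda/\log\log\lambda})$. The difference exceeds any prescribed $\lambda^{o(1)}$ for a generic smooth metric, and a power of $\lambda$ for a generic metric of high but finite smoothness. Power lower bounds are also obtained for arithmetic manifolds in all dimensions $n\geq3$ and for some non-arithmetic surfaces.
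\end{abstract}
\maketitle

\section{Introduction}
\noindent
The remainder in Weyl's law is the part of the eigenvalue count that local geometry does not explain. We bound it from below when the curvature is negative. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$ with negative sectional curvature. Write $\lambda_j^2$, with $\lambda_j\geq0$, for the eigenvalues of the Laplacian, and set $N(\lambda)=\#\{j:\lambda_j\leq\lambda\}$. On a surface, the remainder is $N(\lambda)-\mathrm{Area}(M)\lambda^2/4\pi$. In higher dimension the heat invariants add smooth terms of orders $\lambda^{n-2},\lambda^{n-4},\dots$, and these must be removed as well. To cover every choice at once we put
$$R(\lambda):=N(\lambda)-Q(\lambda),$$
where $Q$ is an {\it arbitrary polynomial}. We write $R=\Omega(f)$ when $\limsup_{\lambda\to\infty}|R(\lambda)|/f(\lambda)>0$.

\bigskip\noindent
With Weyl's main term for $Q$, B\'erard \cite{Berard} proved $R=O(\lambda^{n-1}/\log\lambda)$. The known lower bounds are far smaller. For hyperbolic surfaces they go back to the work of Hejhal \cite{Hejhal} and Randol \cite{Randol1} in the 1970s, and the sharpest form is
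\begin{equation}\label{hejhal}
R(\lambda)=\Omega\left(\sqrt{\log\lambda/\log\log\lambda}\right).
\end{equation}
Arithmetic surfaces are exceptional. They satisfy $R=\Omega(\lambda^{1/2}/\log\lambda)$, by work of Selberg (see \cite{Hejhal}) and of Luo and Sarnak \cite{LS}. Randol \cite{Randol2} conjectured that $O(\lambda^{1/2+\epsilon})$ holds on every hyperbolic surface. For surfaces of variable curvature, Jakobson, Polterovich and Toth \cite{JPT} obtained $R=\Omega((\log\lambda)^{\kappa-\epsilon})$. Their exponent $\kappa$ is defined by a topological pressure, and $\kappa<1/2$ unless the curvature is constant.

\bigskip
Two problems are left by their work. One is to prove a lower bound in dimension $n\geq3$ that survives the removal of the heat terms. The other is the size of $R$ for a generic metric, where random matrix heuristics \cite{Berry} suggest logarithmic fluctuations. The following folklore conjecture is recorded in \cite{JPT}.
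\begin{conj}\label{folk}
On a generic negatively curved surface, the remainder is $O(\lambda^\epsilon)$ for every $\epsilon>0$.
\end{conj}
\noindent
Our main result solves the first problem and addresses the second in the sense of Baire category.
\begin{thm}\label{main}
Let $M$ be a closed manifold of dimension $n\geq2$. Each statement below holds for all polynomials $Q$ simultaneously.
\begin{itemize}
\item For every smooth metric of negative curvature,
$$R(\lambda)=\Omega\left(\sqrt{\frac{\log\lambda\,\log\log\log\lambda}{\log\log\lambda}}\right).$$
\item Let $\omega\geq1$ be non-decreasing, with $\omega(\lambda)=\lambda^{o(1)}$. For a residual set of smooth negatively curved metrics, $R=\Omega(\omega)$.
\item There is $\nu_0=\nu_0(n)$ such that, for every integer $\nu\geq\nu_0$, a residual set of negatively curved $C^\nu$ metrics satisfies $R=\Omega(\lambda^c)$ with some $c=c(g)>0$.
\end{itemize}
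\end{thm}
\noindent
The first statement raises $\kappa$ to $1/2$ for all metrics and in all dimensions. It also improves (\ref{hejhal}) on hyperbolic surfaces. It has the strength of the bound of Bondarenko and Seip \cite{BS} for the zeros of $\zeta$ under the Riemann hypothesis. By the third statement, Conjecture \ref{folk} is false for Baire generic metrics in every sufficiently high finite smoothness class. By the second, in the smooth class its bound cannot be replaced by any fixed subpolynomial function, such as a power of $\log\lambda$. We do not decide the conjecture itself for smooth metrics.

The method comes from the work of Jakobson and Naud \cite{JN} on resonances of infinite area surfaces. They average an approximate trace formula against a Gaussian in the frequency. All off-diagonal terms are then non-negative, so nothing has to be known about the spacing of the lengths. They gain more when the group has few traces, and so do we.
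\begin{thm}\label{arith}
The following power lower bounds hold.
\begin{itemize}
\item Let $n\geq3$. Let $q$ be a quadratic form over a totally real number field $k$, of signature $(n,1)$ at one real place and definite at the others. Let $\Gamma$ be a torsion free co-compact subgroup of finite index in $\SO_0(q,\mathcal O_k)$, and $M=\Gamma\backslash\mathbb H^n$. There is $c>0$ such that, for every $Q$ and all large $T$,
$$\frac1T\int_T^{2T}|R(\lambda)|\,d\lambda\geq c\,\frac{T^{n/2-1}}{\log T}.$$
\item For every $\epsilon>0$ and every large enough genus, there are non-arithmetic closed hyperbolic surfaces whose remainder is $\Omega(\lambda^{1/2-\epsilon})$.
\end{itemize}
\end{thm}
\noindent
Thus Randol's exponent cannot be lowered by excluding arithmetic surfaces. Exponentially large multiplicities of lengths on certain other non-arithmetic surfaces were established in \cite{BCDT}.

In \S2 we fix notation and explain the exponents informally. In \S3 we prove Theorem \ref{main}. We first establish a trace formula for logarithmic times. We then insert a resonator into the Gaussian average and, for the generic statements, move the lengths one at a time. Theorem \ref{arith} is proved in \S4.

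\section{Closed geodesics and heuristics on the exponents}
Closed geodesics are oriented and need not be primitive. The set of primitive ones is $\mathcal P$. For a closed geodesic $\gamma$, let $\ell_\gamma$ be its length, $\ell^\sharp_\gamma$ its primitive length and $P_\gamma$ its linearized Poincar\'e map. Let $J_\gamma$ be the modulus of the determinant of $P_\gamma$ on the unstable space. If the curvature lies in $[-b^2,-a^2]$, the unstable eigenvalues have modulus between $e^{a\ell_\gamma}$ and $e^{b\ell_\gamma}$. Hence
\begin{equation}\label{jac}
(n-1)a\,\ell_\gamma\leq\log J_\gamma\leq(n-1)b\,\ell_\gamma,\qquad |\det(I-P_\gamma)|\asymp J_\gamma.
\end{equation}
One has $\log J_\gamma=\int_\gamma\psi^u$ for a positive H\"older function $\psi^u$ on the unit tangent bundle, and its pressure satisfies $\Pr(-\psi^u)=0$, see \cite{BR}. The exponent of \cite{JPT} is
$$\kappa=\Pr(-\psi^u/2)/\Pr(0).$$
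Convexity gives $\kappa\leq1/2$, with equality only if $\psi^u$ is cohomologous to a constant. On a surface this forces constant curvature \cite{Katok}.

The rest of this section is heuristic and is not used later. Formally,
$$R(\lambda)\approx\frac1\pi\sum_{\gamma\in\mathcal P}J_\gamma^{-1/2}\sin(\lambda\ell_\gamma).$$
By a choice of $\lambda\leq T$ one can align about $\log T$ of the phases. Aligning the shortest geodesics leads to $\kappa$. It is better to order the geodesics by $J_\gamma$ and to align only the first ones, leaving the others to positivity. Since $\Pr(-\psi^u)=0$, the numbers $J_\gamma$ are distributed like the primes, whatever the metric and the dimension. This explains the exponent $1/2$. If the metric may move as well, a perturbation that is small in $C^k$ can align about $T^{c/k}$ phases. This explains the two generic statements.

\section{Proof of the main result}
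The letters $c$ and $C$ denote positive constants that may change from line to line. We write $M=\Gamma\backslash\widetilde M$, where $\widetilde M$ is the universal cover.

\subsection{A trace formula for logarithmic times}
For surfaces, a formula of the following kind is proved in \cite{JPT}. We need it in all dimensions and uniformly in the metric.
\begin{propo}\label{trace}
There are integers $m,\nu_0$, depending only on $n$, with the following property. Every negatively curved $C^{\nu_0}$ metric has an open $C^{\nu_0}$ neighborhood $\V$ such that, for all smooth $g\in\V$, $L\geq2$, $\chi\in C_0^\infty((1,L))$ and $\lambda\geq1$,
$$\sum_j\int\chi(t)e^{it(\lambda-\lambda_j)}dt=\sum_\gamma\frac{\ell_\gamma^\sharp\,\chi(\ell_\gamma)\,e^{i\lambda\ell_\gamma}}{|\det(I-P_\gamma)|^{1/2}}+O\left(\|\chi\|_{C^m}\frac{e^{CL}}{\lambda}\right).$$
The constants depend only on $\V$.
\end{propo}
\noindent{\it Proof}. Normalize $\|\chi\|_{C^m}=1$. Call a function {\it tame} if it is bounded by $e^{CL}$, together with its derivatives up to an order depending only on $n$. All constants below are controlled by the curvature bounds, the systole, the diameter and finitely many derivatives of $g$. This fixes $\nu_0$ and gives the uniformity.

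Integration by parts gives $\sum_j\int\chi(t)e^{it(\lambda+\lambda_j)}dt=O(L/\lambda)$. Up to this error, the left side is the trace of
$$2\int\chi(t)e^{it\lambda}\cos(t\sqrt\Delta)\,dt.$$
Let $K(x,y)$ be the kernel of the same operator on $\widetilde M$. By finite propagation speed it vanishes when $d=d(x,y)>L$. The trace equals $\sum_{\alpha\in\Gamma}\int_{\mathcal F}K(x,\alpha x)\,dx$, where $\mathcal F$ is a fundamental domain, and at most $e^{CL}$ terms are non-zero.

We use Hadamard's parametrix with B\'erard's estimates, see \cite{Berard} and \cite[Chapters 2 and 3]{Sogge}. For $k_0$ large enough and $0<t\leq L$, the kernel of $\cos(t\sqrt\Delta)$ on $\widetilde M$ is
$$\sum_{k=0}^{k_0}u_k(x,y)\,\frac{t\,(t^2-d^2)_+^{k-(n+1)/2}}{\Gamma(k-\frac{n-1}2)}+E(t,x,y).$$
Here the $u_k$ are tame on $\{d\leq L\}$, and $|E|+|\partial_tE|\leq e^{CL}$. (The geodesic flow up to time $CL$ is tame by Gronwall's lemma. The map $\exp_x$ is expanding, so its inverse is tame. The $u_k$ are obtained from these maps by the transport equations, and $E$ is bounded by the energy inequality.)

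For $x=y$, the terms of the sum are smooth on the support of $\chi$, so $K(x,x)=O(e^{CL}/\lambda)$. When $d$ is at least the systole, we write $t^2-d^2=(t-d)(t+d)$ and use the Fourier transform of the distributions $s_+^z/\Gamma(z+1)$. This gives
$$K(x,y)=e^{i\lambda d}\sum_{k=0}^{n}\lambda^{\frac{n-1}2-k}\,b_k(x,y)+O(e^{CL}/\lambda).$$
The $b_k$ are tame and supported in $\{d\leq L\}$, and $b_0$ is $\chi(d)$ times a function independent of $\chi$.

Now group the elements $\alpha\neq1$ into conjugacy classes, which correspond to closed geodesics $\gamma$. Each centralizer is cyclic. After unfolding, we must evaluate
\begin{equation}\label{orb}
\int_0^{\ell_\gamma^\sharp}\int_{\R^{n-1}}e^{i\lambda\phi(s,v)}\,\widetilde b_k(s,v)\,dv\,ds.
\end{equation}
Here $(s,v)$ are Fermi coordinates around the axis of $\alpha$, $\phi=d(x,\alpha x)$, and $\widetilde b_k$ includes the volume density. The projection onto the axis contracts by a factor $1/\cosh(ar)$ at distance $r$. Hence $\phi\leq L$ implies $|v|\leq CL$, and $\phi$ and $\widetilde b_k$ are tame on the support.

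The function $\phi$ is convex along geodesics and takes its minimum $\ell_\gamma$ at $v=0$. Its Hessian in $v$ at that point is the index form of a Jacobi field. It is therefore at least $c\int_0^{\ell_\gamma}(|Y'|^2+|Y|^2)\geq c'|v|^2$, where $Y$ is that field. By Hessian comparison it is also at most $C|v|^2$.

Put $\varrho=e^{-C'L}$ with $C'$ large. On $|w|\leq1$, the functions $\varrho^{-2}(\phi(s,\varrho w)-\ell_\gamma)$ have uniformly bounded derivatives, and their gradient is at least $c|w|$. So the stationary phase expansion \cite[Theorem 7.7.5]{Hormander} applies uniformly on $|v|\leq\varrho$, with parameter $\lambda\varrho^2$. For $|v|\geq\varrho/2$, convexity along rays gives $|\nabla_v\phi|\geq c\varrho$, and we integrate by parts. Thus (\ref{orb}) equals
$$\lambda^{-\frac{n-1}2}e^{i\lambda\ell_\gamma}\left(A_{\gamma,k}+O(e^{CL}/\lambda)\right).$$
Here $|A_{\gamma,k}|\leq e^{CL}$, and $A_{\gamma,0}=A_\gamma\chi(\ell_\gamma)$ with $A_\gamma$ independent of $\chi$ and $\lambda$.

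The left side of the proposition is therefore $\sum_\gamma A_\gamma\chi(\ell_\gamma)e^{i\lambda\ell_\gamma}+O(e^{CL}/\lambda)$. To identify the coefficients, fix $\chi$ supported near a single length and let $\lambda\to\infty$. All closed geodesics are non-degenerate, with Morse index $0$. By the theorem of Duistermaat and Guillemin \cite{DG}, the sum of the $A_\gamma$ over the geodesics of that length equals the sum of the $\ell_\gamma^\sharp|\det(I-P_\gamma)|^{-1/2}$. $\square$

\bigskip
From now on we fix $\V$, small enough that all its metrics have curvature in one interval $[-b^2,-a^2]$. We also fix $\chi_0\in C_0^\infty((c_0,C_0))$, where $c_0>0$, with $\chi_0\geq0$ and
$$\chi_0=1\quad\text{on}\quad\left[\tfrac1{2(n-1)b},\tfrac4{(n-1)a}\right].$$
For $B\geq B_0:=1+2/c_0$, set
$$S_g(\lambda,B)=\sum_j\int\chi_0(t/B)e^{it(\lambda-\lambda_j)}dt,$$
$$D_g(\lambda,B)=\sum_\gamma a_\gamma e^{i\lambda\ell_\gamma},\qquad a_\gamma=\frac{\ell_\gamma^\sharp\,\chi_0(\ell_\gamma/B)}{|\det(I-P_\gamma)|^{1/2}}\geq0.$$
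For smooth $g\in\V$, Proposition \ref{trace} gives
\begin{equation}\label{SD}
S_g(\lambda,B)=D_g(\lambda,B)+O(e^{CB}/\lambda).
\end{equation}
We have $D_g(0,B)\leq e^{CB}$, and (\ref{jac}) shows that
\begin{equation}\label{amp}
a_\gamma\geq cB\,J_\gamma^{-1/2}\quad\text{if }\gamma\in\mathcal P\text{ and }B\leq\log J_\gamma\leq3B.
\end{equation}
\begin{lem}\label{smooth}
Let $g\in\V$, not necessarily smooth, and let $Q$ be a polynomial. For $\lambda\geq1$ and $B\geq B_0$,
$$|S_g(\lambda,B)|\leq C_1B\sup_{[\lambda/2,2\lambda]}|R|+C_2,$$
where $C_1$ depends only on $\chi_0$, and $C_2$ only on $\chi_0$, $g$ and $Q$.
\end{lem}
\noindent{\it Proof}. Let $\psi_0(x)=\int\chi_0(t)e^{itx}dt$ and $\psi(x)=B\psi_0(Bx)$. Since $\chi_0$ vanishes near $0$, the function $\psi$ is orthogonal to all polynomials. With $R=N-Q$ on the whole line, we get
$$S_g(\lambda,B)=\int\psi(\lambda-\mu)\,dR(\mu)=\int\psi'(\lambda-\mu)R(\mu)\,d\mu.$$
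Now $\|\psi'\|_1=B\|\psi_0'\|_1$. The range $|\mu-\lambda|>\lambda/2$ contributes $O(1)$, because $\psi_0$ is a Schwartz function and $R$ grows polynomially. $\square$

\subsection{Facts on the length spectrum}
We need two facts. The first is the prime orbit theorem of Parry and Pollicott \cite{PP2}, in the form given by Sambarino \cite{Sambarino} for H\"older time changes of the geodesic flow. If $f>0$ is H\"older and $\Pr(-hf)=0$, then
$$\#\Big\{\gamma\in\mathcal P:\int_\gamma f\leq t\Big\}\sim\frac{e^{ht}}{ht}.$$
Taking $f=\psi^u$ and $h=1$ gives, as $y\to\infty$,
\begin{equation}\label{pot}
\#\{\gamma\in\mathcal P:y<J_\gamma\leq ey\}\asymp\frac{y}{\log y}.
\end{equation}

The second fact allows the lengths to be moved independently. Similar devices were used by Dolgopyat and Jakobson \cite{DJ} and by Schenck \cite{Schenck} to study gaps in the length spectrum.
\begin{lem}\label{sep}
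There is $C_3=C_3(\V)$ such that the following holds for smooth $g\in\V$, $L\geq2$ and $r=e^{-C_3L}$. Let $X_L$ be the union of the closed geodesics of length at most $L$. Each of them contains a point $x$ such that $X_L$ meets the ball $B(x,r)$ in a single diameter.
\end{lem}
\noindent{\it Proof}. Let $\sigma\neq\sigma'$ be the axes in $\widetilde M$ of elements $\alpha,\alpha'$ with translation lengths $\ell,\ell'\leq L$. Suppose that two points of $\sigma$ at distance $\tau\leq1$ are both within $r$ of $\sigma'$. For suitable unit speed parametrizations, $\dot\sigma(0)$ and $\dot\sigma'(0)$ are then within $Cr/\tau$. By Gronwall's lemma,
$$d(\sigma(s),\sigma'(s))\leq\eta:=e^{CL}r/\tau\qquad(|s|\leq2L).$$
Replacing $\alpha,\alpha'$ by their inverses if necessary, we may assume that they translate forwards. Then $\alpha\alpha'\sigma(0)$ and $\alpha'\alpha\sigma(0)$ are both within $2\eta$ of $\sigma(\ell+\ell')$. If $4\eta$ were less than the systole, $\alpha$ and $\alpha'$ would commute and have the same axis. Hence $\tau\leq e^{CL}r$.

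So the points of a unit segment of $\sigma$ that are within $r$ of $\sigma'$ form a set of measure at most $e^{CL}r$. At most $e^{CL}$ axes $\sigma'$ come within distance $1$ of the segment, since each is the axis of an element moving its midpoint by at most $L+3$. For $C_3$ large, some point of the segment is at distance more than $r$ from all of them, and $r$ is less than the injectivity radius. We take $x$ to be the projection of this point. $\square$

\subsection{Main proof}
We combine the Gaussian average of \cite{JN} with Soundararajan's resonance method \cite{Sound}. The resonator and the choice of its parameters are those of Bondarenko and Seip \cite{BS}, rephrased in terms of entropy. The grouping of nearby frequencies goes back to Aistleitner \cite{Aistleitner}. Note that the lemma assumes nothing about the numbers $\ell_\gamma$.
\begin{lem}\label{res}
Let $D(\lambda)=\sum_{\gamma\in I}a_\gamma e^{i\lambda\ell_\gamma}$ be a finite sum with $a_\gamma\geq0$ and $\ell_\gamma\in\R$. Let $I'\subset I$, and let $p_\gamma\in(0,1/2]$ for $\gamma\in I'$. If $T$ is larger than an absolute constant and
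\begin{equation}\label{entropy}
\sum_{\gamma\in I'}p_\gamma\log\frac e{p_\gamma}+\max_{\gamma\in I'}\log\frac1{p_\gamma}\leq\frac18\log T,
\end{equation}
then
$$\max_{T^{1/4}\leq\lambda\leq T\log T}|D(\lambda)|\geq\frac1{15}\sum_{\gamma\in I'}a_\gamma\sqrt{p_\gamma}-\frac{D(0)}{\sqrt T}.$$
\end{lem}
\noindent{\it Proof}. Let $\xi$ be a random subset of $I'$ containing each $\gamma$ independently with probability $p_\gamma$. Write $\PP(\xi)$ for the probability of a given subset, and set
$$\mathcal M=\{\xi:\PP(\xi)\geq T^{-1/4}\}.$$
Then $\#\mathcal M\leq T^{1/4}$. Removing $\gamma$ from $\xi$ multiplies $\PP(\xi)$ by $(1-p_\gamma)/p_\gamma\geq1$, so $\mathcal M$ is stable under taking subsets. Conditionally on $\gamma\in\xi$, the mean of $-\log\PP(\xi)$ is at most the left side of (\ref{entropy}). Markov's inequality gives
\begin{equation}\label{markov}
\PP(\xi\in\mathcal M,\ \gamma\in\xi)\geq p_\gamma/2.
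\end{equation}
Define $j(\xi)=\lfloor T\sum_{\gamma\in\xi}\ell_\gamma\rfloor$ and
$$r_j=\PP\big(\xi\in\mathcal M,\ j(\xi)=j\big)^{1/2},\qquad Z(\lambda)=\sum_{j\in\Z}r_je^{i\lambda j/T}.$$
We have $\sum r_j^2\leq1$, and so $|Z|^2\leq T^{1/4}$ by the Cauchy--Schwarz inequality. Consider the Gaussian average
\begin{equation}\label{gauss}
\langle F\rangle=\frac1{T\sqrt{2\pi}}\int_\R F(\lambda)e^{-\lambda^2/2T^2}d\lambda,\qquad\langle e^{i\lambda x}\rangle=e^{-T^2x^2/2}.
\end{equation}
Then $\langle|Z|^2\rangle=\sum_{j,k}r_jr_ke^{-(j-k)^2/2}\leq3$. Moreover, for every $\gamma\in I$,
$$\langle e^{i\lambda\ell_\gamma}|Z|^2\rangle=\sum_{j,k}r_jr_k\,e^{-(T\ell_\gamma+j-k)^2/2},$$
which is a sum of non-negative terms.

Fix $\gamma\in I'$. Let $\mathcal M_{jk}$ be the set of $\xi\in\mathcal M$ with $\gamma\in\xi$, $j(\xi)=k$ and $j(\xi\setminus\{\gamma\})=j$. If it is not empty, then $|T\ell_\gamma+j-k|<1$. Also
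$$r_k^2\geq\PP(\mathcal M_{jk}),\qquad r_j^2\geq\frac1{2p_\gamma}\PP(\mathcal M_{jk}).$$
Summing over $j,k$ and using (\ref{markov}), we find
$$\langle e^{i\lambda\ell_\gamma}|Z|^2\rangle\geq\frac{e^{-1/2}}{\sqrt{2p_\gamma}}\cdot\frac{p_\gamma}2\geq\frac{\sqrt{p_\gamma}}5.$$
Dropping the terms with $\gamma\notin I'$ gives $\langle D|Z|^2\rangle\geq\frac15\sum_{I'}a_\gamma\sqrt{p_\gamma}$.

On the other hand, the set where $|\lambda|<T^{1/4}$ or $|\lambda|>T\log T$ has Gaussian measure at most $2T^{-3/4}$. It contributes at most $2D(0)T^{-1/2}$ to $\langle D|Z|^2\rangle$. Since $|D|$ is even, the remaining set contributes at most three times the maximum in the statement. $\square$

\bigskip\noindent
We now prove the {\it first statement} of Theorem \ref{main}. Let $g\in\V$ be smooth, let $T$ be large, and put $A=\log T$ and $B=\log\log T$. For integers $1\leq k\leq B$, set
$$I_k=\{\gamma\in\mathcal P:e^kAB<J_\gamma\leq e^{k+1}AB\},\qquad p_\gamma=\frac{\eta\,e^{-k}}{k^2\log B}\quad(\gamma\in I_k).$$
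Here $\eta>0$ is a small constant, and $I'$ is the union of the $I_k$. On $I'$ we have $B\leq\log J_\gamma\leq3B$, so (\ref{pot}) gives $\#I_k\asymp e^kA$. Therefore
$$\sum_{I'}p_\gamma\log\frac e{p_\gamma}\leq\frac{C\eta A}{\log B}\sum_{k\leq B}\frac{3k+\log\log B+\log(e/\eta)}{k^2}\leq4C\eta A$$
for $T$ large, while $\log(1/p_\gamma)=O(B)$. Hence (\ref{entropy}) holds once $\eta$ is small enough. By (\ref{amp}),
$$\sum_{I'}a_\gamma\sqrt{p_\gamma}\geq c\sum_{k\leq B}e^kA\cdot\frac B{\sqrt{e^kAB}}\cdot\frac{e^{-k/2}}{k\sqrt{\log B}}\geq cB\sqrt{\frac{A\log B}B}.$$
Since $e^{CB}$ is only a power of $\log T$, Lemma \ref{res} and (\ref{SD}) provide $\lambda\in[T^{1/4},T\log T]$ with
$$|S_g(\lambda,B)|\geq cB\sqrt{A\log B/B}.$$
By Lemma \ref{smooth}, $|R|\geq c\sqrt{A\log B/B}$ at some point of $[\lambda/2,2\lambda]$. As $\log\lambda\asymp A$, the first statement follows.

\bigskip\noindent
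The {\it generic statements} rest on the next proposition.
\begin{propo}\label{pert}
For every integer $k\geq\nu_0$ there is $\epsilon=\epsilon(\V,k)>0$ with the following property. For each smooth $g\in\V$ there are $c>0$ and smooth metrics $g_T$, converging to $g$ in $C^k$ as $T\to\infty$, such that
$$|S_{g_T}(T,\epsilon\log T)|\geq c\,T^{\epsilon/2}\quad\text{for all large }T.$$
\end{propo}
\noindent{\it Proof}. Put $B=\epsilon\log T$, $L=C_0B$ and $r=e^{-C_3L}$. For each unoriented primitive closed geodesic $\gamma$ of length at most $L$, choose a point $x_\gamma$ as in Lemma \ref{sep}. The balls $B(x_\gamma,r/2)$ are disjoint. Fix $\beta\in C_0^\infty((-1/2,1/2))$ with $\beta\geq0$ and $\beta=1$ near $0$, and set
$$g_T=e^{2u}g,\qquad u=\sum_\gamma\theta_\gamma\,\beta\big(d(\cdot,x_\gamma)/r\big),\qquad\theta_\gamma\geq0.$$
Along each of these geodesics, $\nabla u$ is tangent to it. So it remains a geodesic of $g_T$, up to parametrization. Its new length depends continuously on $\theta_\gamma$, does not depend on the other parameters, and exceeds $\ell_\gamma$ by at least $cr\theta_\gamma$. We choose $\theta_\gamma\leq C/(rT)$ so that the new length is the first point of $\frac{2\pi}T\Z$ not below $\ell_\gamma$. Then
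$$\|u\|_{C^k}\leq C(g,k)\,r^{-k-1}T^{-1}\leq T^{-1/2}$$
for $T$ large, provided $\epsilon$ is small in terms of $k$, $C_0$ and $C_3$. In particular $g_T\in\V$.

Since $u\geq0$, a free homotopy class of $g_T$-length at most $L$ has $g$-length at most $L$. Each class contains only one closed geodesic. Hence every closed geodesic of $g_T$ of length at most $L$ is an iterate of one of those above, and its length lies in $\frac{2\pi}T\Z$. This gives
$$D_{g_T}(T,B)=D_{g_T}(0,B).$$

By Gronwall's lemma for the Jacobi equation, the perturbation changes $|\det(I-P_\gamma)|$ by at most $e^{CL}T^{-1/2}$. For $\epsilon$ small this tends to $0$. So (\ref{amp}) still bounds the new amplitudes from below, in terms of the old $J_\gamma$. Keeping only the geodesics with $e^B<J_\gamma\leq e^{B+1}$ and using (\ref{pot}) for $g$, we obtain
$$D_{g_T}(0,B)\geq c\,\frac{e^B}B\cdot Be^{-B/2}=c\,T^{\epsilon/2}.$$
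Finally, the error in (\ref{SD}) is $O(T^{C\epsilon-1})$, which is bounded for $\epsilon$ small. $\square$

\bigskip
Let $\nu\geq\nu_0$ be finite or infinite, and let $\V^\nu$ be the set of $C^\nu$ metrics in $\V$. If $\nu=\infty$, let $\omega$ be as in the theorem. If $\nu<\infty$, put $\omega(\lambda)=\lambda^{\epsilon/4}$, where $\epsilon=\epsilon(\V,\nu)$. For integers $m\geq1$, let $\mathcal U_m$ be the set of $g\in\V^\nu$ such that
$$|S_g(T,B)|>mB\,\omega(2T)\quad\text{for some }T\geq m\text{ and }B\geq B_0.$$
By the min-max principle, each $\lambda_j$ is continuous in $g$, and $\lambda_j\geq cj^{1/n}$ locally uniformly. So $S_g(T,B)$ is continuous in $g$, and $\mathcal U_m$ is open.

It is also dense, by Proposition \ref{pert}. For $\nu<\infty$ we use $k=\nu$ and the density of smooth metrics. For $\nu=\infty$, a neighborhood of $g$ contains a $C^k$ ball for some $k$, and $T^{\epsilon/2}$ eventually dominates $\omega(2T)\log T$, however small $\epsilon$ is.

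If $g\in\bigcap_m\mathcal U_m$, Lemma \ref{smooth} shows that $\limsup|R|/\omega=\infty$ for every $Q$. Countably many sets $\V^\nu$ cover the space of negatively curved $C^\nu$ metrics. This proves the second and third statements of Theorem \ref{main}. $\square$

\section{The remainder in the presence of arithmetic groups}
In constant curvature $-1$ the trace formula is exact, and longer times can be used. Put $\rho=(n-1)/2$ and $\lambda_j^2=\rho^2+r_j^2$. For $f\in C_0^\infty((0,\infty))$, let $F(r)=\int f(t)e^{-irt}dt$. Selberg's formula \cite[Chapter XI]{Chavel} reads
\begin{equation}\label{selberg}
\sum_j\big(F(r_j)+F(-r_j)\big)-\int_\R F(r)\mu(r)\,dr=\sum_\gamma\frac{\ell_\gamma^\sharp f(\ell_\gamma)}{|\det(I-P_\gamma)|^{1/2}}.
\end{equation}
Here $\mu$ is a multiple of the Plancherel density. It is a polynomial for $n$ odd, and a polynomial times $r\tanh\pi r$ for $n$ even. We have $|\det(I-P_\gamma)|^{1/2}=e^{\rho\ell_\gamma}(1+O(e^{-\ell_\gamma}))$. We write $e(x)=e^{2\pi ix}$.

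\subsection{Arithmetic manifolds}
We begin with a fact about compact groups.
\begin{lem}\label{haar}
Let $N\geq2$. For all large integers $l$,
$$I_N(l):=\int_{\SO(N)}e(-l\tr h)\,dh\neq0.$$
\end{lem}
\noindent{\it Proof}. The critical points of the trace are the involutions. Those with $p$ eigenvalues $-1$, where $p$ is even, form a connected critical manifold with critical value $N-2p\in\Z$. In the normal directions, the Hessian is negative definite on $\mathfrak{so}(N-p)$ and positive definite on $\mathfrak{so}(p)$. By stationary phase, the leading term of $I_N(l)$ comes from the even $p$ nearest to $N/2$.

This $p$ is unique unless $N\equiv2\pmod4$. In that case there are two manifolds, exchanged by $h\mapsto-h$, whose Hessians have signatures $\pm(N-1)$. Their contributions add up to a non-zero multiple of $\cos(\pi(N-1)/4)$, which does not vanish. $\square$

\bigskip
Let $\Gamma$ be as in the first part of Theorem \ref{arith}, and let $d=[k:\Q]$. The other real places of $k$ give homomorphisms $\sigma_2,\dots,\sigma_d:\Gamma\to\SO(n+1)$. To a closed geodesic $\gamma$, with holonomy $m_\gamma\in\SO(n-1)$, we attach the conjugacy class of
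$$h_\gamma=(m_\gamma,\sigma_2\gamma,\dots,\sigma_d\gamma)\in H:=\SO(n-1)\times\SO(n+1)^{d-1}.$$
By Borel's density theorem \cite{Borel}, $\Gamma$ has dense image in $\SO(n+1)^{d-1}$. By the Howe--Moore theorem, the diagonal flow on $\Gamma\backslash(\SO_0(n,1)\times\SO(n+1)^{d-1})$ is therefore mixing. It is an $H$-extension of the geodesic flow. The Chebotarev theorem of Parry and Pollicott \cite{PP1} then gives, for every continuous class function $\Phi$ on $H$,
\begin{equation}\label{cheb}
\sum_{\gamma\in\mathcal P,\ \ell_\gamma\leq t}\Phi(h_\gamma)=\Big(\int_H\Phi+o(1)\Big)\frac{e^{2\rho t}}{2\rho t}.
\end{equation}

Arithmeticity enters through one observation. The number
$$\tr\gamma=e^{\ell_\gamma}+e^{-\ell_\gamma}+\tr m_\gamma$$
is an algebraic integer of $k$, so the sum of its conjugates is in $\Z$. Fix an integer $l\geq1$ with $I_{n-1}(l)I_{n+1}(l)\neq0$, and put $\Phi(h_1,\dots,h_d)=e(-l\sum_i\tr h_i)$. Then
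$$e(l\,e^{\ell_\gamma})=\Phi(h_\gamma)+O(e^{-\ell_\gamma}),\qquad\int_H\Phi\neq0.$$
Take a non-zero $w\geq0$ in $C_0^\infty((-\frac1{10},\frac1{10}))$. Define $L$ by $2\pi l\,e^L=\frac32T$, and apply (\ref{selberg}) to
$$f(t)=w(t-L)\,e(l\,e^t).$$
Non-primitive geodesics contribute $O(1)$. By (\ref{cheb}) and partial summation, the right side of (\ref{selberg}) is
\begin{equation}\label{geo}
\Big(\int_H\Phi+o(1)\Big)\,e^{\rho L}\int w(s)e^{\rho s}ds,
\end{equation}
and its modulus is at least $cT^\rho$.

We turn to the left side. The phase $2\pi le^t-rt$ has second derivative of size $T$. It has no critical point on the support of $f$ unless $r\in[1.3T,1.7T]$. Hence $|F'(r)|\leq CLT^{-1/2}$ for all real $r$. Outside $[1.2T,1.8T]$, both $F$ and $F'$ are $O((T+|r|)^{-K})$ for every $K$. The same bound holds at the finitely many imaginary points $\pm r_j$.

If $\varsigma$ is a symbol on $\R$, all derivatives of its Fourier transform are bounded on $[1,\infty)$. Integration by parts in $t$ then gives $\int F\varsigma\,dr=O(1)$. This applies to $\mu$ and to the derivative of $r\mapsto Q(\sqrt{r^2+\rho^2})$. So the left side of (\ref{selberg}) equals
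$$-\int_0^\infty F'(r)\,R\big(\sqrt{r^2+\rho^2}\big)\,dr+O(1),$$
and its modulus is at most $CLT^{-1/2}\int_T^{2T}|R|+O(1)$. Comparing with (\ref{geo}), we get
$$\frac1T\int_T^{2T}|R|\geq c\,\frac{T^{\rho-1/2}}{\log T}.$$
Since $\rho-1/2=n/2-1$, the first part of Theorem \ref{arith} is proved. $\square$

\subsection{Non-arithmetic surfaces}
Here $n=2$ and $Q(\lambda)=\mathrm{Area}(M)\lambda^2/4\pi$. Let $\Lambda$ be a convex co-compact subgroup of an arithmetic Fuchsian group, with critical exponent $\delta>1/2$. Let $m(\ell)$ be the number of closed geodesics of length $\ell$ on $\Lambda\backslash\mathbb H^2$. Jakobson and Naud \cite[\S3.2]{JN} proved that, for large $L$,
\begin{equation}\label{mult}
\sum_{|\ell-L|\leq1}m(\ell)^2\geq c\,\frac{e^{(2\delta-1/2)L}}{L^2}.
\end{equation}
The threshold $3/4$ below already appears in their lower bounds for resonances \cite{JN2}.
\begin{propo}\label{sub}
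Suppose that the closed hyperbolic surface $M$ contains the convex core of $\Lambda\backslash\mathbb H^2$ as an embedded subsurface, and that $\delta>3/4$. Then $R=\Omega(\lambda^\beta)$ for every $\beta<\frac{4\delta-3}{10-8\delta}$.
\end{propo}
\noindent{\it Proof}. Suppose that $R=O(\lambda^\beta)$ with $\beta>0$. Take $w\in C_0^\infty((-2,2))$ with $w\geq0$ and $w=1$ on $[-1,1]$. Let $D(\xi)$ be the right side of (\ref{selberg}) for $f(t)=w(t-L)e^{i\xi t}$.

The finitely many imaginary $r_j$ contribute $O(e^{L/2}(1+|\xi|)^{-1})$ to the left side. The counting function of the real $r_j\geq0$ differs from $\int_0^r\mu$ by $R(\sqrt{r^2+1/4})+O(1)$. Integrating by parts, we obtain
$$|D(\xi)|\leq Ce^{L/2}(1+|\xi|)^{-1}+CL(1+|\xi|)^\beta.$$
Now take the Gaussian average (\ref{gauss}) of $|D|^2$ and expand the square. All terms are non-negative. We keep only the pairs of geodesics of equal length lying in the subsurface. By (\ref{mult}),
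$$c\,\frac{e^{(2\delta-3/2)L}}{L^2}\leq\langle|D|^2\rangle\leq C\frac{e^L}T+CL^2T^{2\beta}.$$
Choose $T=e^{(5/2-2\delta+\eta)L}$ with $\eta>0$. Letting $L\to\infty$ and then $\eta\to0$ gives $2\beta(5/2-2\delta)\geq2\delta-3/2$, that is, $\beta\geq\frac{4\delta-3}{10-8\delta}$. $\square$

\bigskip
It remains to produce examples with $\delta$ close to $1$. On a closed arithmetic surface, choose two disjoint simple closed geodesics $\gamma,\gamma'$ whose union does not separate. In the cyclic cover of degree $m$ dual to $\gamma'$, the curve $\gamma$ lifts to non-separating curves of the same length. Cutting along one lift gives a connected surface $Y_m$ of area $\asymp m$, with boundary length independent of $m$. It is the convex core of $\Lambda_m\backslash\mathbb H^2$, where $\Lambda_m$ is a convex co-compact subgroup of an arithmetic group.

Consider the function equal to $1$ on $Y_m$ that decreases linearly to $0$ within distance $1$ in the funnels. Its Rayleigh quotient is $O(1/m)$. By Patterson's theorem \cite{Patterson}, for large $m$ we have $\delta_m>1/2$ and $\delta_m(1-\delta_m)=O(1/m)$. Hence $\delta_m\to1$, and the exponent in Proposition \ref{sub} tends to $1/2$.

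Fix $m$ so that this exponent exceeds $1/2-\epsilon$. Glue to $Y_m$ any hyperbolic surface of positive genus with two boundary geodesics of length $\ell_\gamma$. In every large genus this gives uncountably many closed surfaces, and only countably many of them are arithmetic. This completes the proof of Theorem \ref{arith}. $\square$

\end{document}
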